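\documentclass[11pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ex}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\tO}{\tilde O}
\newcommand{\Lazy}{Lazy algorithm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\begin{document}

\title{A projection-type algorithm for linear programming\\ at the cost of least squares}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $A\in\Z^{m\times n}$ have full row rank, let $b\in\Z^m$, and let $L\ge mn$ be the encoding size of $(A,b)$. The {\em linear programming feasibility problem} asks to decide whether
\begin{equation}\label{eq:main}
Ax=b,\qquad x\ge 0
\end{equation}
has a solution, and to find one if it does. Chubanov showed that projection steps in the tradition of Agmon \cite{Agmon} and Motzkin and Schoenberg \cite{MS} solve this problem in polynomial time when they are combined with rescaling. V\'egh and Zambelli \cite{VZ} gave such an algorithm with $O([n^5/\log n]L)$ arithmetic operations. It makes $O([n/\log n]L)$ calls to an $O(n^4)$ subroutine, the Bubble algorithm. Chubanov \cite{Chubanov} obtained $O(n^4L)$, and Dadush, V\'egh and Zambelli \cite{DVZ} obtained $O((m^3n+mn^2)L)$; see also Hoberg and Rothvoss \cite{HR}.

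Interior point methods have better bounds. Fix any $\omega\in[2,3]$ such that $k\times k$ matrices can be multiplied in $O(k^\omega)$ operations; every $\omega>9/4$ is now known to qualify \cite{OAI-MM,Pass}. We use $\tO$ to hide powers of $\log n$. Anstreicher \cite{Anstreicher} achieved $O([n^3/\log n]L)$. Cohen, Lee and Song \cite{CLS} achieved $n^{o(1)}(n^\omega+n^{2.5-\alpha/2}+n^{2+1/6})L$, where $\alpha$ is the dual exponent of matrix multiplication. Van den Brand \cite{Brand} derandomized this result, and Jiang et al.\ \cite{JSWZ} replaced $1/6$ by $1/18$ with a randomized method.\footnote{Song and Zhang \cite{SZ} list one further paper, from 2026, among the matrix multiplication time algorithms for $m=\Theta(n)$. We have not seen it, and claim no priority for the exponent $\omega$ in that case.} For rectangular matrices, van den Brand et al.\ gave randomized algorithms with $\tO((mn+m^3)L)$ \cite{BLSS} and then $\tO((mn+m^{2.5})L)$ operations \cite{BLL}. Linear programming has also recently been solved in strongly polynomial time \cite{OAI-LP}. The exponent there stands at $50$ \cite{LTF}, so these algorithms are faster only for very large $L$.

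The natural target for the cost per bit is $\tO(mn+m^\omega)$, the known cost of solving one dense least squares problem to inverse polynomial accuracy. We reach this target for all $m$, $n$ and $\omega$.

\begin{theorem}\label{thm:main}
Problem (\ref{eq:main}) can be solved
\begin{enumerate}
\item[(a)] by a Las Vegas algorithm, in an expected number of $\tO((mn+m^\omega)L)$ operations;
\item[(b)] by a deterministic algorithm, in $O((n^\omega+n^2\log n)L)$ arithmetic operations on numbers of polynomial size. If $\omega>2$, this improves to $O([n^\omega/\log n]L)$.
\end{enumerate}
\end{theorem}

Take $\omega$ close to $9/4$ and $n=m^a$. Then part (a) improves on all the above bounds by a polynomial factor for $1<a<3/2$, and its cost per bit is nearly linear in $mn$ for $a>5/4$. Part (b) spends less than one matrix multiplication per bit. In part (a) we count operations on real numbers, including square roots, exponentials, logarithms and uniform draws from $[0,1]$. We bound encoding sizes only for part (b). We do not know whether (a) can be derandomized, or whether $mn$ can be replaced by the number of nonzero entries of $A$.

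As in \cite{VZ}, the algorithm alternates between choosing a diagonal scaling and running a subroutine that makes many cheap projection steps in that fixed scaling. The difference is in the progress made by one call. The Bubble algorithm halves the bound on at least one variable. Our subroutine, the {\em \Lazy}, divides the whole duality gap by a constant, using only $\tO(n)$ coordinate updates. The projection is not updated during a call, so we need no inverse maintenance, which is the source of the additional terms in \cite{CLS,Brand,JSWZ}.

Several ingredients are borrowed. Between calls we keep a point in the wide neighborhood of the central path \cite{MTY}, and we identify the optimal face as in \cite{GY}. The subroutine uses exponential weights, as in \cite{GK,HR}. The coordinate methods of Carmon et al.\ \cite{CJST} for matrix games, whose cost is governed by row and column norms, suggest that $\tO(n^2)$ randomized operations should suffice once a projection matrix is known. Updating a coordinate only after it has moved enough goes back to Karmarkar \cite{Karmarkar}, and detecting such coordinates by sketches over dyadic time windows follows \cite{BLSS,BLL}. The new points are the potential argument of Section~\ref{sec:lazy}, which pays for the updates and works with any bounded oblique projection, and the construction of such a projection in Section~\ref{sec:projection}.

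\subsection{The LP algorithm}\label{sec:LP}

Let $\one$ be the all-ones vector and $e^i$ the $i$th unit vector. With $A':=(A,-b)$, consider the standard auxiliary program
\begin{equation}\label{eq:aux}
\min\ x_{n+2}\quad\text{subject to}\quad
\begin{pmatrix}A'&-A'\one\\ \one^\top&1\end{pmatrix}x=\begin{pmatrix}0\\ n+2\end{pmatrix},\quad x\ge0 .
\end{equation}
Its matrix has full row rank. {\em From now on $A,b,m,n$ refer to (\ref{eq:aux})}, and $c:=e^n$ is its objective. In this notation, (\ref{eq:main}) is feasible if and only if (\ref{eq:aux}) has a feasible point with $x_n=0<x_{n-1}$, and dividing such a point by $x_{n-1}$ gives a solution. Let $\Delta=2^{O(L)}$ bound the absolute values of the subdeterminants of $A$; Hadamard's inequality provides such a bound.

A {\em pair} is a vector $(x,s)$ with $Ax=b$ and $s\in c+\mathrm{im}(A^\top)$, with no sign constraints. Its {\em gap} is $x^\top s$. Any two pairs satisfy $(x-x^0)^\top(s-s^0)=0$, that is,
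\begin{equation}\label{eq:gap}
x^\top s=x^\top s^0+s^\top x^0-(x^0)^\top s^0 .
\end{equation}
Thus the gap is an affine function on the set of pairs. A pair is {\em $\gamma$-central} if $x,s>0$ and $x_is_i\ge x^\top s/(\gamma n)$ for all $i$. We fix
$$\beta:=2560,\qquad\text{an integer }\gamma\in[\beta^2,\beta^2n],\qquad G:=160\gamma n .$$
The algorithm maintains a $\gamma$-central pair, starting with $(\one,\one+e^n)$.

Given a positive diagonal matrix $D$ and $\theta>0$, a {\em rescaling} replaces $A,c,x,s$ by $AD$, $\theta Dc$, $D^{-1}x$, $\theta Ds$. It multiplies every product $x_is_i$ by $\theta$, so it preserves centrality. Let $(x,s)$ be $16\gamma$-central. We choose $\theta$ and the entries of $D$ to be powers of two such that the rescaled pair $(x^0,s^0)$ has gap in $[32\gamma n,64\gamma n)$ and $x^0_i/s^0_i\in[\frac12,2)$ for all $i$. We call this {\em balancing}. Then $x_i^0s_i^0\ge2$ and $(x_i^0)^2+(s_i^0)^2\le\frac52x_i^0s_i^0$, so
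\begin{equation}\label{eq:input}
x^0\ge\one,\qquad s^0\ge\one,\qquad \|x^0\|^2+\|s^0\|^2\le G .
\end{equation}
Here $\|\cdot\|$ is the Euclidean norm, or the spectral norm for matrices. Most of the paper is devoted to the following theorem.

\begin{theorem}\label{thm:lazy}
Given a pair $(x^0,s^0)$ satisfying (\ref{eq:input}), a pair $(\bar x,\bar s)$ with
\begin{equation}\label{eq:output}
\bar x^\top\bar s\le\beta^2n\qquad\text{and}\qquad \min\{\bar x_i,\ \bar s_i,\ \bar x_i+\bar s_i-\beta\}\ge-1/\gamma\quad(i=1,\ldots,n)
\end{equation}
can be found
\begin{enumerate}
\item deterministically in $O(\gamma^3n^2\log n)$ arithmetic operations, given the matrix $A^\top(AA^\top)^{-1}A$;
\item with probability at least $1/2$ in $\tO(mn)$ operations, if $\gamma=\beta^2$ and we are given $A$ and a matrix $R\in\R^{m\times n}$ with $RA^\top=I$ and $\|A^\top R\|\le6$.
\end{enumerate}
\end{theorem}

\begin{claim}\label{claim:mix}
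Let $\lambda:=\beta^2n/G$. Then $(x',s'):=(1-\lambda)(\bar x,\bar s)+\lambda(x^0,s^0)$ is a $\gamma$-central pair with gap at most $2\beta^2n$.
\end{claim}
\begin{proof}
The gap is affine, so it is at most $\beta^2n+\lambda G/2\le2\beta^2n$. Since $2/\gamma\le\lambda\le1/160$, we have $x'_i,s'_i\ge\lambda/2$ and $x'_i+s'_i\ge\beta/2$. Hence $x_i's_i'\ge\lambda\beta/8=2\beta^2/\gamma$.
\end{proof}

An {\em iteration} of the LP algorithm balances the current pair, applies Theorem~\ref{thm:lazy} and Claim~\ref{claim:mix}, and undoes the rescaling. This divides the gap by at least $16\gamma/\beta^2$. We stop when the next claim applies.

\begin{claim}\label{claim:round}
Let $(x,s)$ be $\gamma$-central with gap $\zeta<1/(4\gamma n^2\Delta^3)$. Let $V:=\{i: x_i\ge1/(\gamma n\Delta)\}$, and let $V_0\subseteq V$ index a maximal independent subset of the columns in $V$. If (\ref{eq:main}) is feasible, then there is a unique solution $x'$ of $Ax'=b$ that vanishes outside $V$ and agrees with $x$ on $V\setminus V_0$. It satisfies $x'\ge0$ and $x'_n=0<x'_{n-1}$.
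\end{claim}
\begin{proof}
The optimum of (\ref{eq:aux}) is $0$. The union $V^*$ of the supports of the optimal vertices contains $n-1$ but not $n$. Nonzero entries of vertices are at least $1/\Delta$. Every optimal vertex $v$ satisfies $s^\top x-s^\top v=c^\top(x-v)=x_n$, so $x_n\le\zeta$ and $s^\top v\le\zeta$. For $i\in V^*$ we get $s_i\le\Delta\zeta$, and centrality gives $i\in V$.

Write $x$ as a convex combination of vertices. The non-optimal ones have total weight at most $\Delta\zeta$, so some optimal $\hat x$ has $\|x-\hat x\|_1\le2n\Delta\zeta$. It follows that $V=V^*$. Thus $b$ is spanned by the columns in $V_0$, and $x'$ exists and is unique. Cramer's rule applied to $A(x'-\hat x)=0$ gives $\|x'-\hat x\|_\infty\le2n\Delta^2\zeta$. Hence $\|x'-x\|_\infty<1/(\gamma n\Delta)$, and $x'$ is positive on $V$.
\end{proof}

So one Gaussian elimination, at cost $O(m^2n)=O(mL)$, either solves (\ref{eq:main}) or shows that it is infeasible. It is preceded by $O(\log(n\Delta)/\log(16\gamma/\beta^2))$ iterations.

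The matrix $A^\top(AA^\top)^{-1}A$ can be computed in $O(n^\omega)$ operations by block inversion \cite{Strassen}. The choice $\gamma=\beta^2$ therefore gives the first bound of Theorem~\ref{thm:main}(b). If $\omega>2$, choose $\gamma=\beta^2\lceil n^{(\omega-2)/4}\rceil$. Then an iteration costs $O(n^\omega)$ and there are $O(L/\log n)$ iterations, which gives the second bound. Encoding sizes are treated in Section~\ref{sec:sizes}, and Theorem~\ref{thm:main}(a) in Section~\ref{sec:fast}.

\subsection{Oblique projections}

Fix $(x^0,s^0)$ satisfying (\ref{eq:input}), and a matrix $\Pi=A^\top R$ with $RA^\top=I$ and $\|\Pi\|\le6$. Then $\Pi^2=\Pi$ and $A(I-\Pi)^\top=0$. The orthogonal projection $A^\top(AA^\top)^{-1}A$ is one such matrix. For $p,q\in\R^n$ define
$$\eta:=\Pi^\top(p-x^0),\qquad \rho:=(I-\Pi)(q-s^0),\qquad E:=\|\eta\|^2+\|\rho\|^2,$$
\begin{equation}\label{eq:response}
x:=p-\eta+(I-\Pi)^\top\rho,\qquad s:=q-\rho+\Pi\eta .
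\end{equation}
We call $(x,s)$ the {\em response} to $(p,q)$. It is an affine function of $(p,q)$.

\begin{lemma}\label{lemma:response}
The response to $p,q\ge0$ is a pair, and
\begin{gather}
p^\top s+q^\top x=x^\top s+p^\top q+E,\qquad \|x-p\|^2+\|s-q\|^2\le100E,\label{eq:identity}\\
x^\top s\ge\one^\top(p+q)-E/4-101G.\label{eq:gap lower}
\end{gather}
\end{lemma}
\begin{proof}
It is a pair because $x-x^0=(I-\Pi)^\top(p-x^0+\rho)$ and $s-s^0=\Pi(q-s^0+\eta)$. We have $\eta^\top\rho=0$, $\Pi^\top\eta=\eta$ and $(I-\Pi)\rho=\rho$. Expanding now gives $(x-p)^\top(s-q)=-E$, which is the identity in (\ref{eq:identity}). The inequality there follows from $\|\Pi\|,\|I-\Pi\|\le7$. Finally, (\ref{eq:gap}), (\ref{eq:input}) and Cauchy--Schwarz give $x^\top s\ge\one^\top(p+q)-10\sqrt{EG}-G/2$, and $10\sqrt{EG}\le E/4+100G$.
\end{proof}

\section{The \Lazy}\label{sec:lazy}

Condition (\ref{eq:output}) has three inequalities for every index $i$. We label them $k=(i,1),(i,2),(i,3)$, and define $g(x,s)\in\R^{3n}$ by
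$$g_{i1}:=s_i,\qquad g_{i2}:=x_i,\qquad g_{i3}:=x_i+s_i-\beta .$$
The algorithm accumulates these slacks in a vector $z\in\R^{3n}$. It also keeps an outdated copy $\hat z$ of $z$, and weights $w_k\ge0$ with $|w_k-e^{-\hat z_k}|\le\delta$, where $\delta>0$ is small. To {\em refresh} $i$ means to set $\hat z_k:=z_k$ and recompute $w_k$ for the three labels of $i$. We refresh often enough that
\begin{equation}\label{eq:invariant}
(1+w_k)(z_k-\hat z_k)^2\le\delta^2\qquad\text{for all }k
\end{equation}
holds at the start of every step. The algorithm is shown in Figure~\ref{fig:lazy}; the step length $h$ and the horizon $T$ are fixed below. The error vector $\xi$ will be needed in Section~\ref{sec:fast}. It is zero in the deterministic version.

\begin{figure}[h]{\sl
\noindent{\bf \Lazy}\medskip

\noindent{\bf Input:} A pair $(x^0,s^0)$ satisfying (\ref{eq:input}), and a projection $\Pi=A^\top R$.

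\noindent{\bf Output:} A pair $(\bar x,\bar s)$.\medskip

\noindent Set $z:=0$, $\hat z:=0$, $w:=\one$.

\noindent{\bf For} $t=1,\ldots,T/h$, do

\noindent\hspace{.5cm}Let $p_i:=w_{i1}+w_{i3}$ and $q_i:=w_{i2}+w_{i3}$ for all $i$;

\noindent\hspace{.5cm}Let $(x,s)$ be the response to $(p,q)$;

\noindent\hspace{.5cm}Set $z:=z+h\,g(x,s)+\xi$;

\noindent\hspace{.5cm}Refresh indices so that (\ref{eq:invariant}) holds.

\noindent{\bf Endfor;}

\noindent Output the average $(\bar x,\bar s)$ of the $T/h$ responses.}
\caption{The \Lazy}\label{fig:lazy}
\end{figure}

Consider one step. Write $g=g(x,s)=f+r$, where $f:=g(p,q)$, and let
$$\Phi:=\sum_ke^{-z_k},\qquad \Phi':=\sum_ke^{-z_k-hg_k},\qquad M:=G+\one^\top(p+q)+p^\top q+E .$$
The quantity $M$ will bound both the errors and the rate of refreshes. The next lemma shows that whenever $M$ is much larger than $G$, the potential $\Phi$ falls at a rate proportional to $M$.

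\begin{lemma}\label{lemma:step}
There is an absolute constant $\kappa\in\Z$, $\kappa\ge6$, with the following property. Let $\delta\le1/\kappa$, $U\ge G$ and $h=\delta/U$. If (\ref{eq:invariant}) holds and $\Phi\le U$, then $\Phi\le\kappa M$, $\sum_k(1+w_k)=O(U)$, and
\begin{gather}
\|r\|^2+\sum_k(1+w_k)(1+|f_k|)+\sum_k\sqrt{1+w_k}\,|g_k|=O(M),\label{eq:M}\\
\Phi'-\Phi\le h\,(103G-M/4),\label{eq:drop}\\
\Phi'-\Phi\le h\,(-x^\top s+\beta^2n/2+\kappa\delta M).\label{eq:drop gap}
\end{gather}
\end{lemma}
\begin{proof}
All implied constants are absolute and do not depend on $\kappa$. By (\ref{eq:identity}), $\|r\|^2\le300E$. From the definitions, $\sum_kw_k\le\one^\top(p+q)$ and $\sum_k|f_k|\le2\cdot\one^\top(p+q)+\beta n$. Moreover,
$$\sum_kw_k|f_k|\le\sum_i\big(w_{i1}q_i+w_{i2}p_i+w_{i3}(p_i+q_i+\beta)\big)=2p^\top q+\beta\sum_iw_{i3}.$$
This bounds the first two terms of (\ref{eq:M}). For the third, use $\sqrt{1+w_k}\,|g_k|\le(1+w_k)(1+|f_k|)+r_k^2$.

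Let $u_k:=e^{-z_k}$. By (\ref{eq:invariant}),
\begin{equation}\label{eq:u-w}
|u_k-w_k|\le\delta+2e^{-\hat z_k}|z_k-\hat z_k|\le3\delta\sqrt{1+w_k}.
\end{equation}
Hence $1+u_k$ and $1+w_k$ are within a factor $2$ of each other. This gives $\Phi=O(M)$ and $\sum_k(1+w_k)=O(U)$. Therefore $\|f\|_\infty=O(U)$ and $\|r\|=O(\|p\|+\|q\|+\sqrt G)=O(U)$. For $\kappa$ large we get $h\|g\|_\infty\le1$, and so
$$\Phi'-\Phi\le-h\,w^\top g+h\,(w-u)^\top g+h^2\sum_ku_kg_k^2 .$$
The second term on the right is $O(h\delta M)$ by (\ref{eq:u-w}) and (\ref{eq:M}). So is the third, because
$$\sum_ku_kg_k^2\le2\|f\|_\infty\sum_ku_k|f_k|+2U\|r\|^2=O(UM).$$
For the first term, (\ref{eq:identity}) and $2\beta w_{i3}\le\beta^2+w_{i3}^2\le\beta^2+p_iq_i$ give
$$w^\top g=p^\top s+q^\top x-\beta\sum_iw_{i3}\ge x^\top s+E+\tfrac12p^\top q-\tfrac12\beta^2n .$$
This proves (\ref{eq:drop gap}). By (\ref{eq:gap lower}) and $\beta^2n\le G$, the last expression is at least $M/2-103G$. For $\kappa$ large the two terms $O(h\delta M)$ sum to at most $hM/4$, and (\ref{eq:drop}) follows.
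\end{proof}

We now fix
$$U:=414\kappa G,\qquad T:=2\gamma\lceil\log_2U\rceil,\qquad \delta\le\frac n{413\kappa G}\ \text{ with }1/\delta\in\Z,\qquad h:=\delta/U .$$
Let $\Phi_t,\Phi'_t,M_t,\xi^t$ be the values in step $t$, and let $\epsilon_t:=\Phi_{t+1}-\Phi'_t$ be the effect of $\xi^t$ on the potential. A run is {\em regular before step $t$} if $|\epsilon_1+\dots+\epsilon_j|\le n$ for all $j<t$. It is {\em regular} if this holds for all $j\le T/h$.

\begin{lemma}\label{lemma:run}
If the run is regular before step $t$, then $\Phi_t\le U$ and $h\sum_{j\le t}M_j\le413GT$. If the run is regular and $\sum_t\xi^t_k\le\ln U$ for all $k$, then the output satisfies (\ref{eq:output}).
\end{lemma}
\begin{proof}
We prove $\Phi_t\le U$ by induction, for $t\le T/h+1$. We have $\Phi_1=3n$. For $t>1$, let $t_0<t$ be the last earlier step with $\Phi_{t_0}<412\kappa G$. By (\ref{eq:drop}), $\Phi'_{t_0}\le\Phi_{t_0}+G$. For $t_0<j<t$ we have $M_j\ge\Phi_j/\kappa\ge412G$, so $\Phi'_j\le\Phi_j$. Also $\epsilon_{t_0}+\dots+\epsilon_{t-1}\le2n\le G$. Hence $\Phi_t\le U$.

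Next, $\sum_{j\le t}(\Phi'_j-\Phi_j)=\Phi'_t-3n-\sum_{j<t}\epsilon_j\ge-4n$. Summing (\ref{eq:drop}) therefore gives $h\sum_{j\le t}M_j\le412GT+16n\le413GT$.

Suppose that the run is regular. Since the gap is affine, $\bar x^\top\bar s$ is the average gap of the responses. Summing (\ref{eq:drop gap}) gives
$$T\,\bar x^\top\bar s\le4n+\beta^2nT/2+413\kappa\delta GT\le\beta^2nT .$$
At the end $\Phi\le U$, so $-\ln U\le z_k=Tg_k(\bar x,\bar s)+\sum_t\xi^t_k$. Thus $g_k(\bar x,\bar s)\ge-2\ln U/T\ge-1/\gamma$.
\end{proof}

\subsection{Counting the refreshes}

We prove part 1 of Theorem~\ref{thm:lazy}. Take $\xi=0$ and $\delta=n/(413\kappa G)$, and refresh $i$ only when one of its labels violates (\ref{eq:invariant}). The output is correct by Lemma~\ref{lemma:run}. The number of steps is $TU/\delta=O(\gamma^3n\log n)$.

The weights of $i$ are constant between its refreshes. So when $i$ is refreshed, one of its labels $k$ has $h\sum\sqrt{1+w_k}\,|g_k|>\delta$, where the sum is over the steps since the previous refresh of $i$, or since the start. By (\ref{eq:M}) and Lemma~\ref{lemma:run}, the total number of refreshes is
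$$O\Big(\frac h\delta\sum_tM_t\Big)=O(GT/\delta)=O(\gamma^3n\log n).$$

Given the response, a step costs $O(n)$. For the orthogonal projection, (\ref{eq:response}) becomes
\begin{equation}\label{eq:orthogonal}
x=x^0+(I-\Pi)(p+q-x^0-s^0),\qquad s=p+q-x .
\end{equation}
After a refresh we can thus update the response in $O(n)$ operations, using one column of $\Pi$. We take the new weights to be integer multiples of $\delta$. If $z_k\ge\lceil\log_2(1/\delta)\rceil$, we set $w_k:=0$. Otherwise $|z_k|=O(\log n)$, since $z_k\ge-\ln U$. Then $O(\log n)$ terms of the Taylor series give $e^{-z_k}$ within $\delta/2$, and a binary search with $O(\log n)$ comparisons finds the nearest nonnegative multiple of $\delta$. The total cost is $O(\gamma^3n^2\log n)$.

\subsection{Bounding the encoding sizes}\label{sec:sizes}

The entries of $(x^0,s^0)$ lie in $[1,\sqrt G]$, and those of the pair in Claim~\ref{claim:mix} lie in $[\lambda/2,4\beta^2n/\lambda]$. Hence the binary exponents of $\theta$ and of the entries of $D$ change by $O(\log n)$ from one iteration to the next. In particular balancing costs $O(n\log n)$ operations, and $\theta$, $D$ and $\Pi$ have size polynomial in $L$ throughout. The same holds for the matrices formed during block inversion, which are products of blocks of Schur complements and their inverses.

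The weights are multiples of $\delta$ and are $O(U)$. By (\ref{eq:orthogonal}), the responses, the vector $z$ and the new pair are therefore images of the old pair under affine maps of polynomial size. This size bound does not depend on the size of the old pair. So each iteration adds only polynomially many bits to a common denominator of the current pair, and all numbers have polynomial size. This completes the proof of Theorem~\ref{thm:main}(b).

\section{Improving the cost of an iteration to $\tO(mn+m^\omega)$}\label{sec:fast}

When $n$ is much larger than $m$, we can afford neither to form $AA^\top$ nor to inspect every coordinate in every step. Section~\ref{sec:projection} deals with the first obstacle, and Sections~\ref{sec:sampling} and~\ref{sec:monitor} with the second. Throughout, $\gamma=\beta^2$. We write $K$ for a sufficiently large constant, and {\em with high probability} means that the failure probability can be made smaller than any fixed power of $1/n$. The columns of $A$ are $a_1,\ldots,a_n$; by (\ref{eq:aux}) they are nonzero.

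\subsection{Computing a bounded projection}\label{sec:projection}

We move $x$ within the feasible region so that, after balancing, $\tO(m)$ columns dominate $AA^\top$. We use two known facts about nonzero vectors $a_1,\ldots,a_n$ spanning $\R^m$.
\begin{enumerate}
\item[(F1)] Their {\em leverage scores} are $\sigma^*_i=a_i^\top(\sum_ja_ja_j^\top)^{-1}a_i$. Their {\em $\ell_1$ Lewis weights} are the unique $\tau^*_i>0$ with $(\tau_i^*)^2=a_i^\top(\sum_ja_ja_j^\top/\tau^*_j)^{-1}a_i$. Both sum to $m$. With high probability, both can be approximated within a factor $2$ in $\tO(mn+m^\omega)$ operations \cite{CLM,CP}.
\item[(F2)] Suppose $1\ge\pi_i\ge\min\{1,K\sigma^*_i\log n\}$. Independently for each $i$, let $v_i=1/\pi_i$ with probability $\pi_i$, and $v_i=0$ otherwise. With high probability, $\frac12\sum_ia_ia_i^\top\preceq\sum_iv_ia_ia_i^\top\preceq\frac32\sum_ia_ia_i^\top$ \cite{CLM}.
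\end{enumerate}

\begin{lemma}\label{lemma:projection}
Let $(x,s)$ be a $\gamma$-central pair. In $\tO(mn+m^\omega)$ operations, with probability at least $1/2$, we can find a $16\gamma$-central pair $(x',s)$ with gap at most $4x^\top s$, and a matrix $R$ such that $RA^\top=I$ and $\|A^\top R\|\le6$ hold after balancing $(x',s)$.
\end{lemma}
\begin{proof}
Rescale so that $x=\one$. Using (F1), let $\tau_i$ approximate the Lewis weights of the $a_i$, and let $\sigma_i$ approximate the leverage scores of the vectors $a_i/\sqrt{s_i}$. Let $H:=\sum_ia_ia_i^\top/\tau_i$; we do not compute this matrix. Write $\|y\|_H=\sqrt{y^\top Hy}$. Then $\|a_i\|^2_{H^{-1}}\le2(\tau_i^*)^2\le9\tau_i^2$, so the vectors $a_i/\sqrt{\tau_i}$ have leverage scores at most $9\tau_i$.

Draw $v$ as in (F2) with $\pi_i:=\min\{1,K(\tau_i+\sigma_i)\log n\}$, increasing $K$ as needed, and let $J$ be its support. With high probability $|J|=\tO(m)$ and
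\begin{equation}\label{eq:spectral}
\tfrac12H\preceq\tilde H:=\sum_i\frac{v_i}{\tau_i}a_ia_i^\top\preceq\tfrac32H,\qquad
\sum_i\frac{v_i}{s_i}a_ia_i^\top\succeq\frac12\sum_i\frac1{s_i}a_ia_i^\top .
\end{equation}
Let $y^*:=H^{-1}A(v-\one)$. Then $a_i^\top y^*/\tau_i=\sum_j(v_j-1)a_i^\top H^{-1}a_j/\tau_i$ is a sum of independent terms of mean zero. Terms with $\pi_j=1$ vanish. The others have absolute value at most $9\tau_j/\pi_j\le9/(K\log n)$, and total variance at most
$$\sum_j\frac{(a_i^\top H^{-1}a_j)^2}{\tau_i^2\,\tau_jK\log n}=\frac{\|a_i\|^2_{H^{-1}}}{\tau_i^2K\log n}\le\frac9{K\log n}.$$
By Bernstein's inequality, with high probability $|a_i^\top y^*|\le\tau_i/4$ for all $i$, and then $\|y^*\|_H^2\le m$. By Markov's inequality, $v^\top s\le4\cdot\one^\top s$ with probability at least $3/4$. Assume that all these events occur.

Compute $\tilde H^{-1}$ in $\tO(m^\omega)$ operations. Starting from $y=0$, repeat $y:=y+\frac12\tilde H^{-1}(A(v-\one)-Hy)$. By (\ref{eq:spectral}), each round multiplies $\|y-y^*\|_H$ by at most $2/3$, and it costs $O(mn)$. After $O(\log n)$ rounds, $\|y-y^*\|_H\le1/12$. Then $y':=\tilde H^{-1}(A(v-\one)-Hy)$ has $\|y'\|_H\le1/6$. Set
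$$\chi_i:=(a_i^\top y+v_i\,a_i^\top y')/\tau_i,\qquad x':=\tfrac12(\one+v-\chi).$$
We have $A\chi=Hy+\tilde Hy'=A(v-\one)$, so $Ax'=A\one=b$. Also $|\chi_i|\le\frac14+\frac14+\frac12v_i$, so $\frac14(\one+v)\le x'\le\frac34(\one+v)$. Hence the gap grows by a factor of at most $4$, and $(x',s)$ is $16\gamma$-central.

By (\ref{eq:spectral}),
$$\sum_{i\in J}\frac{x_i'}{s_i}a_ia_i^\top\succeq\frac18\sum_i\frac1{s_i}a_ia_i^\top\succeq\frac16\sum_{i\notin J}\frac{x_i'}{s_i}a_ia_i^\top .$$
A rescaling multiplies all the matrices $(x'_i/s_i)a_ia_i^\top$ by the same number, and after balancing the ratios $x_i'/s_i$ lie in $[\frac12,2]$. So the balanced matrix satisfies $AA^\top\preceq28A_JA_J^\top$, where $A_J$ is $A$ with the columns outside $J$ set to zero. Compute $R:=(A_JA_J^\top)^{-1}A_J$ in $\tO(mn+m^\omega)$ operations. Then $RA^\top=I$ and $\|A^\top R\|^2=\|A^\top(A_JA_J^\top)^{-1}A\|\le28$.
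\end{proof}

Theorem~\ref{thm:main}(a) follows from this lemma and part 2 of Theorem~\ref{thm:lazy}. Indeed, precede each iteration by Lemma~\ref{lemma:projection}, and cut it off after $\tO(mn+m^\omega)$ operations. With probability at least $1/4$ we obtain a $\gamma$-central pair whose gap is at most a quarter of the old one. This outcome can be verified in $O(mn)$ operations, since $s$ only ever changes by vectors of the form $A^\top y$. If the test fails, we repeat the iteration. It remains to prove part 2 of Theorem~\ref{thm:lazy}.

\subsection{Sampling the response}\label{sec:sampling}

The following data structure is a variant of those in \cite{BLSS,BLL}.

\begin{lemma}\label{lemma:sampler}
A matrix $B\in\R^{N\times d}$, $N\le3n$, can be preprocessed in $\tO(Nd)$ operations so as to support two requests:
\begin{enumerate}
\item replace a row, in $\tO(d)$ operations;
\item given $y\in\R^d$, draw independent Poisson variables with means $(By)_k^2$, $k=1,\ldots,N$, and list the nonzero ones, in $\tO(d(1+\|By\|^2))$ expected operations.
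\end{enumerate}
More precisely, consider an algorithm making $n^{O(1)}$ requests, which may depend on earlier answers. Its run can be coupled with a run receiving ideal answers so that, with high probability, no failure occurs. Until a failure, the two runs agree and the cost bounds hold.
\end{lemma}
\begin{proof}
Pad $B$ with zero rows so that $N=2^\ell$, $\ell\ge1$, and build a complete binary tree on the rows. Let $\Gamma$ be a normalized random sign matrix with $O(\log^3n)$ rows and $N$ columns. For each fixed vector $a$, with high probability $\|\Gamma a\|^2$ is within a factor $1\pm\frac1{10\ell}$ of $\|a\|^2$ \cite{Achlioptas}. Each node $I$ stores $\Gamma B_I$, where $B_I$ is $B$ with the rows not below $I$ set to zero. This gives the preprocessing and replacement costs.

For a query $y$, each number $W_I:=\|\Gamma B_Iy\|^2$ can be computed in $\tO(d)$ operations. A {\em failure} is a query for which some $W_I$ is not within a factor $1\pm\frac1{10\ell}$ of $\|B_Iy\|^2$. Let $W$ be the value at the root. Start a Poisson number of independent walks at the root, with mean $4W$. A walk moves to a child $I$ with probability proportional to $W_I$. When it reaches a leaf $k$, it knows the probability $\pi_k$ of its path. Unless the query is a failure, $\pi_k\ge\frac12(By)_k^2/\|By\|^2$. Accept the walk with probability $(By)_k^2/(4W\pi_k)\le1$. The numbers of accepted walks at the leaves are then independent Poisson variables with the required means.

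Thus, for each fixed $\Gamma$, the actual and the ideal run have the same distribution until the first failure. The ideal run is independent of $\Gamma$, so a union bound over its queries and the nodes shows that with high probability there is no failure.
\end{proof}

From now on we analyze the run with ideal answers. We have $G,U=O(n)$ and $T=O(\log n)$. Take $w_k=e^{-\hat z_k}$ and $\delta:=1/(KT)$ with $K$ an integer, so that there are $T/h=\tO(n)$ steps.

We maintain $\psi:=A(p-x^0)$ and $\varphi:=R(q-s^0)$, at cost $O(m)$ per refresh. The vectors $\eta=R^\top\psi$ and $\rho=q-s^0-A^\top\varphi$ are not computed. Each has the form $By$, where $B$ has at most $m+1$ columns and a refresh changes at most one row. Let $\mu:=100h/\delta$. In every step we draw independent Poisson variables $N_j,N'_j$ with means $\mu(1+\eta_j^2)$ and $\mu(1+\rho_j^2)$. This is done by Lemma~\ref{lemma:sampler}, adding a Poisson number, with mean $\mu n$, of uniformly random indices. We form the sparse vectors
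$$\tilde\eta_j:=\frac{N_j\eta_j}{\mu(1+\eta_j^2)},\qquad\tilde\rho_j:=\frac{N_j'\rho_j}{\mu(1+\rho_j^2)},$$
and the products $R\tilde\eta$ and $A\tilde\rho$. Given the past, the expected cost is
\begin{equation}\label{eq:sampling cost}
\tO\big(m(1+\mu(n+E))\big)=\tO(m(1+hM)).
\end{equation}
The step adds $h\,g(\tilde x,\tilde s)$ to $z$, implicitly, where
$$\tilde x:=p-\eta+\rho-\Pi^\top\tilde\rho,\qquad\tilde s:=q-\rho+\Pi\tilde\eta .$$
In other words, $\xi=h\,(g(\tilde x,\tilde s)-g(x,s))$. For the analysis we stop the run as soon as it ceases to be regular, and let $\xi^t$ and $\epsilon_t$ be zero from then on. By Lemma~\ref{lemma:run}, every step executed starts with $\Phi\le U$, and $h\sum_tM_t=\tO(n)$.

\begin{claim}\label{claim:noise}
With probability at least $0.9$, the run is regular and $\sum_t\xi_k^t\le\ln U$ for all $k$.
\end{claim}
\begin{proof}
Condition on the past. We can write $\xi_k=\sum_j\nu_j(X_j-\Ex X_j)$, where the $X_j$ are the $2n$ Poisson variables of the step. The rows and columns of $\Pi$ have norm at most $6$. Hence $|\nu_j|\le3h/\mu\le1/2$ and $\sum_j\nu_j^2\,\Ex X_j\le72h^2/\mu\le\delta h$. Since $\Ex e^{\vartheta\xi_k}=\exp\sum_j(e^{\vartheta\nu_j}-1-\vartheta\nu_j)\Ex X_j$, we obtain
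\begin{equation}\label{eq:noise}
\Ex\xi_k=0,\qquad\Ex\xi_k^2\le\delta h,\qquad1\le\Ex e^{\vartheta\xi_k}\le e^{\vartheta^2\delta h}\quad(|\vartheta|\le2).
\end{equation}
In particular $\Ex(e^{-\xi_k}-1)^2\le e^{4\delta h}-1$. Now $\epsilon_t=\sum_ke^{-z_k-hg_k}(e^{-\xi_k}-1)$, and $\Phi'\le2U$ by (\ref{eq:drop}). So $\epsilon_t$ has conditional mean between $0$ and $O(U\delta h)$. By Minkowski's inequality, its conditional variance is $O(U^2\delta h)$. Over all steps the means sum to $O(n/K)$ and the variances to $O(n^2/K)$. For $K$ large, Doob's maximal inequality shows that the run is regular with probability at least $0.95$.

By (\ref{eq:noise}) we also have $\Ex\exp(\sum_t\xi_k^t)\le e^{\delta T}\le e$. So the probability that $\sum_t\xi^t_k>\ln U$ for some $k$ is at most $3en/U<0.05$.
\end{proof}

\subsection{Finding the indices to refresh}\label{sec:monitor}

Let $R_i$ be the $i$th column of $R$. Then
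$$\tilde x_i-p_i=(q_i-s_i^0)-a_i^\top\varphi-R_i^\top(\psi+A\tilde\rho),\qquad
\tilde s_i-q_i=-(q_i-s_i^0)+a_i^\top(\varphi+R\tilde\eta).$$
So step $t$ adds $hf+By^t$ to $z$, where
$$y^t:=h\,(1,\ \varphi,\ \psi+A\tilde\rho,\ \varphi+R\tilde\eta)\in\R^{3m+1},\qquad By^t=hr+\xi .$$
Here $B$ is an explicit matrix with $3n$ rows. The three rows of $B$ and the three entries of $f$ that belong to $i$ change only when $i$ is refreshed. We store the prefix sums of the vectors $y^t$. Any $z_k$ can then be computed from $\hat z_k$ in $O(m)$ operations.

A {\em window} is a set of steps of the form $\{a2^\ell+1,\ldots,(a+1)2^\ell\}$. Let $\Lambda=O(\log n)$ be the number of window lengths. Every interval of steps is a disjoint union of at most $2\Lambda$ windows. An index and its labels are {\em idle} in a window $I$ if the index is not refreshed between two steps of $I$. For an idle label $k$, and for any index $i$, let
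$$Q_{I,k}:=(1+w_k)\Big(\sum_{t\in I}(By^t)_k\Big)^2,\qquad\Omega_i:=\sum_{j=1}^3(1+w_{ij})(1+|f_{ij}|).$$
After each step we refresh $i$ if one of the following holds, where the initialization counts as a refresh.
\begin{enumerate}
\item[(R1)] At least $\delta/(2h\Omega_i)$ steps have passed since $i$ was last refreshed.
\item[(R2)] A window $I$ has just ended, $i$ is idle in $I$, and $Q_{I,k}\ge(\delta/(4\Lambda))^2$ for a label $k$ of $i$.
\end{enumerate}
These rules ensure (\ref{eq:invariant}). Indeed, suppose that $i$ is not refreshed, and consider the steps since its last refresh. By (R1), the terms $hf_k$ contribute at most $\delta/2$ to $\sqrt{1+w_k}\,|z_k-\hat z_k|$. By (R2), the terms $(By^t)_k$ contribute at most $2\Lambda\cdot\delta/(4\Lambda)=\delta/2$.

Rule (R1) is implemented by a priority queue. Each time it applies to $i$, the sum of $h\Omega_i$ over the steps since the last refresh is at least $\delta/2$. By (\ref{eq:M}) we have $\sum_i\Omega_i=O(M)$, so it applies $O(h\sum_tM_t/\delta)=\tO(n)$ times in total. For (R2) we need the following bound.

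\begin{claim}\label{claim:Q}
Let $Q$ be the sum of $Q_{I,k}$ over all completed windows $I$ and all labels $k$ idle in $I$. Then $\Ex Q=\tO(n)$.
\end{claim}
\begin{proof}
Writing $r^t$ for the vector $r$ in step $t$, we have
$$Q_{I,k}\le2(1+w_k)\Big(h\sum_{t\in I}r_k^t\Big)^2+2(1+w_k)\Big(\sum_{t\in I}\xi_k^t\Big)^2 .$$
Since $k$ is idle, (R1) gives $(|I|-1)h(1+w_k)\le\delta/2$. Also $h(1+w_k)=O(hU)=O(\delta)$. Thus $|I|h(1+w_k)=O(1)$, and by Cauchy--Schwarz the first term is $O(h\sum_{t\in I}(r^t_k)^2)$. By (\ref{eq:M}), the first terms sum to $O(\Lambda h\sum_tM_t)=\tO(n)$.

In the second term, $w_k$ equals its value at the start of $I$. Use that value and sum over all labels, idle or not. By (\ref{eq:noise}) and Lemma~\ref{lemma:step}, the expectation of this sum, given the state at the start of $I$, is $O(U\delta h|I|)$. The total over all windows is $O(\Lambda U\delta T)=\tO(n)$.
\end{proof}

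Rule (R2) applies at most $(4\Lambda/\delta)^2Q$ times. To implement it, we keep one copy of the data structure of Lemma~\ref{lemma:sampler} for each window length. Its $k$th row is $\sqrt{1+w_k}$ times the $k$th row of $B$ if $k$ has been idle so far in the current window, and zero otherwise. A refresh causes $O(1)$ row replacements in each copy: the rows are set to zero, and their new values are inserted before the next window begins. When a window $I$ ends, we query its copy with
$$\frac{4\Lambda}\delta\sqrt{K\ln n}\ \sum_{t\in I}y^t .$$
A label that meets the threshold of (R2) is missed with probability at most $n^{-K}$, and we count a miss as a further kind of failure. Each listed label is tested exactly in $O(m)$ operations. So (R2) is applied exactly until a failure. The expected cost for $I$ is $\tO(m(1+\sum_kQ_{I,k}))$, and there are $\tO(n)$ windows.

We can now add up the costs. Preprocessing takes $\tO(mn)$ operations. By (\ref{eq:sampling cost}) and Claim~\ref{claim:Q}, the sampling, the queries and the refreshes take $\tO(mn)$ expected operations. The averages $\bar p,\bar q$ of $p,q$ over all steps are accumulated at cost $O(1)$ per refresh. The output $(\bar x,\bar s)$ is the response to $(\bar p,\bar q)$, and is computed exactly from $A$ and $R$ in $O(mn)$ operations.

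Cut the algorithm off at ten times the resulting bound on the expected cost. By Claim~\ref{claim:noise}, Lemma~\ref{lemma:run} and Markov's inequality, it finishes with a pair satisfying (\ref{eq:output}) with probability at least $0.8$, less the probability of a failure. This is at least $1/2$, which proves part 2 of Theorem~\ref{thm:lazy} and completes the proof of Theorem~\ref{thm:main}.

\begin{thebibliography}{99}\small

\bibitem{Achlioptas} D.~Achlioptas. Database-friendly random projections: Johnson--Lindenstrauss with binary coins. {\em J. Comput. Syst. Sci.} 66, 2003.

\bibitem{Agmon} S.~Agmon. The relaxation method for linear inequalities. {\em Canad. J. Math.} 6, 1954.

\bibitem{Anstreicher} K.~M. Anstreicher. Linear programming in $O([n^3/\ln n]L)$ operations. {\em SIAM J. Optim.} 9, 1999.

\bibitem{Brand} J.~van den Brand. A deterministic linear program solver in current matrix multiplication time. {\em SODA}, 2020.

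\bibitem{BLL} J.~van den Brand, Y.~T. Lee, Y.~P. Liu, T.~Saranurak, A.~Sidford, Z.~Song, D.~Wang. Minimum cost flows, MDPs, and $\ell_1$-regression in nearly linear time for dense instances. {\em STOC}, 2021.

\bibitem{BLSS} J.~van den Brand, Y.~T. Lee, A.~Sidford, Z.~Song. Solving tall dense linear programs in nearly linear time. {\em STOC}, 2020.

\bibitem{CJST} Y.~Carmon, Y.~Jin, A.~Sidford, K.~Tian. Coordinate methods for matrix games. {\em FOCS}, 2020.

\bibitem{Chubanov} S.~Chubanov. A polynomial projection algorithm for linear feasibility problems. {\em Math. Program.} 153, 2015.

\bibitem{CLM} M.~B. Cohen, Y.~T. Lee, C.~Musco, C.~Musco, R.~Peng, A.~Sidford. Uniform sampling for matrix approximation. {\em ITCS}, 2015.

\bibitem{CLS} M.~B. Cohen, Y.~T. Lee, Z.~Song. Solving linear programs in the current matrix multiplication time. {\em STOC}, 2019.

\bibitem{CP} M.~B. Cohen, R.~Peng. $\ell_p$ row sampling by Lewis weights. {\em STOC}, 2015.

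\bibitem{DVZ} D.~Dadush, L.~A. V\'egh, G.~Zambelli. Rescaling algorithms for linear conic feasibility. arXiv:1611.06427.

\bibitem{GK} M.~D. Grigoriadis, L.~G. Khachiyan. A sublinear-time randomized approximation algorithm for matrix games. {\em Oper. Res. Lett.} 18, 1995.

\bibitem{GY} O.~G\"uler, Y.~Ye. Convergence behavior of interior-point algorithms. {\em Math. Program.} 60, 1993.

\bibitem{HR} R.~Hoberg, T.~Rothvoss. An improved deterministic rescaling for linear programming algorithms. arXiv:1612.04782.

\bibitem{JSWZ} S.~Jiang, Z.~Song, O.~Weinstein, H.~Zhang. Faster dynamic matrix inverse for faster LPs. arXiv:2004.07470.

\bibitem{Karmarkar} N.~Karmarkar. A new polynomial-time algorithm for linear programming. {\em Combinatorica} 4, 1984.

\bibitem{LTF} Y.~Li, J.~Tang, C.~Fang. Strongly polynomial linear programming in $O(nm^2+m^{50})$ operations. arXiv:2612.15390.

\bibitem{MTY} S.~Mizuno, M.~J. Todd, Y.~Ye. On adaptive-step primal-dual interior-point algorithms for linear programming. {\em Math. Oper. Res.} 18, 1993.

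\bibitem{MS} T.~S. Motzkin, I.~J. Schoenberg. The relaxation method for linear inequalities. {\em Canad. J. Math.} 6, 1954.

\bibitem{OAI-MM} OpenAI. An upper bound of 9/4 for the matrix multiplication exponent. Preprint, github.com/openai/math, October 2026.

\bibitem{OAI-LP} OpenAI. Strongly polynomial linear programming. Preprint, github.com/openai/math, November 2026.

\bibitem{Pass} R.~Pass. Matrix multiplication from polynomial packings: a constructive and elementary proof of $\omega\le9/4$. arXiv:2610.28627.

\bibitem{SZ} Z.~Song, R.~Zhang. A matrix Lee--Sidford barrier and faster semidefinite programming. arXiv:2611.30757.

\bibitem{Strassen} V.~Strassen. Gaussian elimination is not optimal. {\em Numer. Math.} 13, 1969.

\bibitem{VZ} L.~A. V\'egh, G.~Zambelli. A polynomial projection-type algorithm for linear programming. {\em Oper. Res. Lett.} 42, 2014. arXiv:1307.4334.

\end{thebibliography}

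\end{document}
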